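# Nonlinear Landau damping and uniform-in-time convergence of splitting methods for Vlasov–Poisson in Gevrey-3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every consistent splitting method with real coefficients for the Vlasov–Poisson system on $\mathbb T^d\times\mathbb R^d$ exhibits nonlinear Landau damping near Penrose-stable equilibria. A method of order $p$ converges with order $p$ uniformly for all positive times. There is no frequency filter or CFL condition, and the data need only be small in Gevrey-3, the critical class for the equation itself. Time discretization can strengthen individual plasma echoes by an unbounded factor. We show that such echoes are rare by counting integer points near a curve.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The Vlasov–Poisson system is
$$
\partial_tF+v\cdot\nabla_xF+E[F]\cdot\nabla_vF=0,\qquad E[F]=\nabla\Delta^{-1}(\rho-\bar\rho),\qquad \rho=\int F\,dv, \tag{1}
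$$
where $\bar\rho$ is the mean of $\rho$. Since Cheng and Knorr [CK], a standard way to integrate it has been to alternate free flights and kicks,
$$
\mathcal T_tF=F(x-tv,v),\qquad \mathcal P_tF=F(x,v-tE[F](x)).
$$
A splitting method with step $h$ and real coefficients is
$$
F^{n+1}=\mathcal T_{a_mh}\,\mathcal P_{b_{m-1}h}\,\mathcal T_{a_{m-1}h}\cdots\mathcal P_{b_0h}\,\mathcal T_{a_0h}F^n. \tag{2}
$$
It has *order* $p\ge1$ if, as formal series in noncommuting variables,
$$
e^{a_0h\mathsf X}e^{b_0h\mathsf Y}\cdots e^{b_{m-1}h\mathsf Y}e^{a_mh\mathsf X}=e^{h(\mathsf X+\mathsf Y)}+O(h^{p+1}). \tag{3}
$$
In particular $\sum a_\alpha=\sum b_\alpha=1$. Negative coefficients are allowed. The Cheng–Knorr (Strang) scheme has $p=2$.

Landau damping is the usual benchmark for these schemes. We address whether they reproduce it, at the nonlinear level, for all time.

### Previous results

For equation (1), nonlinear Landau damping is due to Mouhot and Villani [MV]. It was extended to Gevrey exponents above $1/3$ in [BMM, GNR], and to the exponent $1/3$ by Ionescu, Pausader, Wang and Widmayer [IPWW]. A recent preprint of Luo [L] constructs solutions whose profiles have unbounded Sobolev norm, from small data just below this regularity.

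For the schemes (2), convergence on bounded time intervals was proved by Einkemmer and Ostermann [EO] for Strang splitting. Casas, Crouseilles, Faou and Mehrenberger [CCFM] treated higher orders.

The closest all-time result is that of Faou, Horsin and Rousset [FHR]. They prove damping and uniform convergence for Lie and Strang splitting of the Vlasov-HMF model. Its force has only the Fourier modes $\pm1$, so it has no echo cascades. Uniform-in-time splitting estimates are also known for dispersing solutions of Schrödinger equations [CS, B].

To my knowledge, neither nonlinear damping nor uniform-in-time convergence was known for (2) with the Coulomb force, even for Strang splitting with analytic data in one dimension.

### The result

Write $\hat u(k,\xi)=(2\pi)^{-d}\iint ue^{-ik\cdot x-i\xi\cdot v}\,dx\,dv$ and $\langle X\rangle=(1+|X|^2)^{1/2}$, and set
$$
\|u\|_{\lambda,M}^2=\sum_{|\alpha|\le M}\sum_{k\in\mathbb Z^d}\int e^{2\lambda\langle k,\xi\rangle^{1/3}}|\partial_\xi^\alpha\hat u(k,\xi)|^2\,d\xi .
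$$
Let $\mu(v)$ be real with $\int\mu=1$, and put $\hat\mu(\xi)=\int\mu e^{-i\xi\cdot v}dv$. The Penrose condition is
$$
\inf_{k\ne0,\ \operatorname{Re}z\ge0}\Big|1+\int_0^\infty e^{-zt}\,t\hat\mu(kt)\,dt\Big|>0. \tag{4}
$$
For $F^0=F(0)=\mu+f_0$, define the profiles
$$
g^n(x,v)=F^n(x+nhv,v)-\mu(v),\qquad g(t,x,v)=F(t,x+tv,v)-\mu(v).
$$

**Theorem.** Fix $d\ge1$, an integer $M>d/2$, $\lambda_0\in(0,1]$, and a method (2) of order $p\ge1$. Assume (4) and $\|\mu\|_{\lambda_0,M+p}<\infty$. There are $\varepsilon_0,h_0,c,C>0$ such that the following holds for every $h\in(0,h_0]$ and every real $f_0$ with $\varepsilon:=\|f_0\|_{\lambda_0,M+p}\le\varepsilon_0$.

**(a) Damping.** For all $n\ge0$, $\|g^n\|_{\lambda_0/8,M+p}\le C\varepsilon$. The density $\rho^n$ of $F^n$ satisfies
$$|\widehat{\rho^n}(k)|\le C\varepsilon\, e^{-\frac{\lambda_0}{8}\langle k,knh\rangle^{1/3}}\qquad(k\neq0).$$

**(b) Scattering.** There is $g_h^\infty$ with $\|g^n-g_h^\infty\|_{\lambda_0/64,M}\le C\varepsilon e^{-c(nh)^{1/3}}$.

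**(c) Uniform convergence.** The exact solution is global, $g(t)$ has a limit $g^\infty$, and
$$
\sup_{n\ge0}\|g^n-g(nh)\|_{\lambda_0/64,M}+\|g_h^\infty-g^\infty\|_{\lambda_0/64,M}\le C\varepsilon h^p .
$$

In the original variables, (c) gives, for all $n$,
$$
\|F^n-F(nh)\|_{L^2\cap L^\infty}\le C\varepsilon h^p,\qquad \|E[F^n]-E[F(nh)]\|_{L^\infty}\le C\varepsilon h^pe^{-c(nh)^{1/3}}.
$$
If $M>d/2+2$, it also shows that the total energy is conserved up to $C\varepsilon h^p$ for all time. As in [FHR], only time is discretized.

### Method

We start from the key idea of [FHR]. The numerical profile solves the exact profile equation with time replaced by a step function, so the scheme acts as a quadrature rule for a convergent integral. We combine this with energy and density estimates in the style of [BMM, GNR, IPWW].

The Coulomb force creates a new obstacle, which we describe informally for $d=1$. An echo from mode $k+1$ to mode $k$ at time $t$ has height $t/k$ and duration $1/k$. Its strength is therefore $\eta/k^3$, where $\eta=kt$. Multiplying these strengths over $k$ gives the growth $e^{C\eta^{1/3}}$ behind the Gevrey-3 threshold.

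If $hk\gg1$ and a kick falls inside the echo, the duration becomes $h$ and the strength becomes $h\eta/k^2$. Estimating every echo this way would require Gevrey-2 data.

Such coincidences do occur, even consecutively. Suppose kicks take place at all integer times. The identity $(k+\nu)(k^2-k\nu+\nu^2)=k^3+\nu^3$ then aligns the modes $k+\nu$ with kick times, for bounded $\nu$ and arbitrarily large $k$. We therefore estimate whole chains of echoes (Proposition 5), which is the main new step.

## 2. The scheme as a Vlasov equation

Implicit constants never depend on $h$, time or frequency. Define
$$
\widehat{Q_t(q,w)}(k,\xi)=-\sum_{l\ne0}\frac{l\cdot(\xi-kt)}{|l|^2}\,\hat q(l,lt)\,\hat w(k-l,\xi-lt). \tag{5}
$$
Equivalently, $Q_t(q,w)=-E(x+tv)\cdot(\nabla_v-t\nabla_x)w$, where $E$ is the field of $q(x-tv,v)$. For real $q$, the operator $Q_t(q,\cdot)$ is a divergence-free vector field, hence skew-symmetric on $L^2$. The exact profile solves $\partial_tg=Q_t(g,\mu+g)$.

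Let $c_\alpha=a_0+\dots+a_\alpha$. For $j=nm+\alpha$ with $0\le\alpha<m$, put
$$
t_j=(n+c_\alpha)h,\quad b_j=b_\alpha,\quad \sigma_j=jh/m,\quad \tau_j=1+\sigma_j,\quad I_j=[\sigma_j,\sigma_{j+1}).
$$
Kick $j$ occurs after a total free flight $t_j$. Conjugating it by $\mathcal T_{t_j}$ shows that $g^n=g_h(nh)$, where $g_h$ is continuous, $g_h(0)=f_0$, and
$$
\partial_\sigma g_h=mb_j\,Q_{t_j}(g_h,\mu+g_h)\qquad(\sigma\in I_j). \tag{6}
$$
By the explicit formulas for $\mathcal T$ and $\mathcal P$, the function $g_h$ is global and stays in every Sobolev space with weight $\langle v\rangle^{M+p}$.

Take $h_0\le1$ so small that $|t_j-\sigma|\le Ch\le\frac12$ on $I_j$. Then $\langle k,kt_j\rangle\asymp|k|\tau_j$ for $k\ne0$. For $i<j$,
$$
t_j-t_i\ge-1,\qquad |t_j-t_i|\lesssim\sigma_j-\sigma_i\le\tau_j .
$$
The $t_i$ form $m$ progressions of step $h$. Hence, for $c>0$, $l\neq0$ and any $\xi$,
$$
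h\sum_ie^{-c|\xi-lt_i|^{1/3}}\lesssim h+|l|^{-1}. \tag{7}
$$

For a weight $A(k,\xi)$, let $\|u\|_A$ be the norm above with $A$ in place of $e^{\lambda\langle k,\xi\rangle^{1/3}}$. Suppose $\log A$ is uniformly Lipschitz and the number of moments exceeds $d/2$. Sobolev embedding on unit balls then gives
$$
\sum_k\sup_\xi A(k,\xi)^2|\hat u(k,\xi)|^2\lesssim\|u\|_A^2. \tag{8}
$$

**Lemma 1.** If $0<\lambda'<\lambda''$, $M'>d/2$ and $n\ge0$, then for some $c>0$,
$$
\|\partial_t^nQ_t(q,w)\|_{\lambda',M'}\lesssim e^{-c|t|^{1/3}}\|q\|_{\lambda'',M'+n}\|w\|_{\lambda'',M'+n}.
$$

*Proof.* Put $Y=(l,lt)$ and $X'=(k,\xi)-Y$. Each $t$-derivative of (5) puts at most one $\xi$-derivative on $\hat q$ or $\hat w$. All coefficients are polynomially bounded in $\langle Y\rangle$ and $\langle X'\rangle$. Use $\langle X'+Y\rangle^{1/3}\le\langle X'\rangle^{1/3}+\langle Y\rangle^{1/3}$, and apply (8) to the $q$ factor. The spare radius absorbs the coefficients and leaves a factor $e^{-c\langle l,lt\rangle^{1/3}}$, which we sum over $l\ne0$. ∎

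In Sections 3–6 we fix $\lambda\in(0,\lambda_0/8]$. The number of moments is $M$ or $M+p$, and is omitted from the notation.

## 3. Weights and the energy estimate

We use a variant of the weight of [IPWW]. With $\tau=1+\sigma$ and $y=R^{1/3}$, set
$$
\Lambda(\sigma,R)=\lambda y+\frac\lambda4\Big(y\tau^{-0.01}+\frac{y^2}{y+\sqrt\tau}\Big),\qquad A(\sigma,X)=e^{\Lambda(\sigma,\langle X\rangle)}.
$$
We have $\lambda\le\partial_y\Lambda\le\frac32\lambda$. Hence $\lambda y\le\Lambda\le\frac32\lambda y$ and $0\le\partial_R\Lambda\le\frac\lambda2R^{-2/3}$. At a fixed time it follows that
$$
A(X+Y)\le A(X)e^{\beta\langle Y\rangle^{1/3}},\qquad
\beta=\begin{cases}3\lambda/2&\text{always},\\ \lambda/2&\text{if }\langle Y\rangle\le\langle X\rangle.\end{cases} \tag{9}
$$
Moreover,
$$
-\partial_\sigma\Lambda=\frac{\lambda}{400}\,y\tau^{-1.01}+\frac\lambda8\,\tau^{-1/2}\big(1+\sqrt\tau/y\big)^{-2}, \tag{10}
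$$
and both terms decrease in $\tau$.

Fix $\theta=0.31$. For $k\neq0$, $R=\langle k,kt_j\rangle$ and $0\le\sigma\le\sigma_j$,
$$
2(\tau_j^\theta-\tau^\theta)\le\Lambda(\sigma,R)-\Lambda(\sigma_j,R)+C. \tag{11}
$$
Indeed, the left side is at most $2(\tau_j-\tau)\tau_j^{-0.69}$. By (10), the decrement of $\Lambda$ is at least $c(\tau_j-\tau)\tau_j^{1/3-1.01}$, which is larger once $\tau_j$ is large.

To justify the energy estimate, we use the bounded weights $A^L(\sigma,X)=e^{\Lambda(\sigma,\langle X\rangle_L)}$, where $\langle X\rangle_L=\min(\langle X\rangle,L)$. For given $\sigma$ and $t$, put
$$
\mathcal E(q)^2=\sum_{l\ne0}|l|^{-2}A(\sigma,(l,lt))^2|\hat q(l,lt)|^2 .
$$

**Lemma 2.** For real $q$, uniformly in $\sigma\ge0$ and $L\geq 1$,
$$
|\operatorname{Re}\langle Q_t(q,u),u\rangle_{A^L}|\lesssim\langle t\rangle\,\mathcal E(q)\,\|u\|^2_{\langle X\rangle_L^{1/6}A^L},\qquad
\|Q_t(q,w)\|_A\lesssim\langle t\rangle\,\mathcal E(q)\,\|w\|_{2\lambda}.
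$$

*Proof.* Let $X=(k,\xi)$, $Y=(l,lt)$, $X'=X-Y$ and $R=\min(\langle X\rangle,\langle X'\rangle)$. The quantity $\xi-kt$ is the same for $X$ and $X'$, so $|\xi-kt|\le\langle t\rangle R$. We claim that
$$
A^L(X)+R|A^L(X)-A^L(X')|\lesssim\min(R,L)^{1/3}\big(\langle l\rangle^{-d}+\langle k-l\rangle^{-d}\big)A(Y)A^L(X'). \tag{12}
$$

Suppose first that $\langle X'\rangle\ge\min(\langle Y\rangle,L)$. Then both weights on the left are at most $A^L(X')e^{\frac\lambda2\langle Y\rangle^{1/3}}$. Their logarithms differ by at most $\frac\lambda2|Y|R^{-2/3}$, and they agree if $R\ge L$. Since $A(Y)\ge e^{\lambda\langle Y\rangle^{1/3}}$, this gives (12) with $\langle l\rangle^{-d}$.

Otherwise both weights are at most $A(Y)e^{\frac\lambda2\langle X'\rangle^{1/3}}$, while $A^L(X')\ge e^{\lambda\langle X'\rangle^{1/3}}$. This gives (12) with $\langle k-l\rangle^{-d}$.

Now apply $A^L\partial_\xi^\alpha$ to (5). In the term where no derivative hits $\xi-kt$, skew-symmetry lets us replace $A^L(X)$ by $A^L(X)-A^L(X')$. The other terms have coefficients $O(|l|^{-1}A^L(X))$. Apply (12), Cauchy–Schwarz in $\xi$, and Young's inequality in $k$, noting that $\langle\cdot\rangle^{-d}\in\ell^2(\mathbb Z^d)$. This proves the first bound.

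The second follows in the same way from $\langle X'\rangle A(X)\lesssim\langle k-l\rangle^{-d}A(Y)e^{2\lambda\langle X'\rangle^{1/3}}$. ∎

## 4. The discrete Volterra equation

Let $H(t)=t\hat\mu(kt)$ and $\omega(\xi)=e^{-2\lambda|\xi|^{1/3}}$. By (8), applied to $\mu$ and $v\mu$,
$$
|H(t)|\lesssim|k|^{-1}\omega(kt)^2,\qquad |H'(t)|\lesssim\omega(kt)^2 .
$$

We use one result from the continuous linear theory, [IPWW, Lemma 2.1]. Assume (4) and, for some $\lambda'\in(0,1]$,
$$
\sup_\xi e^{\lambda'\langle\xi\rangle^{1/3}}\big(|\hat\mu|+|\xi||\nabla\hat\mu|\big)+\|\nabla\mu\|_{\lambda',\lfloor d/2\rfloor+1}<\infty .
$$
Then the equation $y+H*y=S$ on the half-line is solved by $y=S-\Gamma_k*S$, where $|\Gamma_k(t)|\lesssim e^{-0.95\lambda'|kt|^{1/3}}$. We may take $\lambda'=0.9\lambda_0$, so $|\Gamma_k(t)|\lesssim\omega(kt)^2$.

**Lemma 3.** If $h_0$ is small, $k\neq0$, and $\rho_j+h\sum_{i<j}b_iH(t_j-t_i)\rho_i=S_j$ for all $j$, then
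$$
|\rho_j|\le|S_j|+Ch\sum_{i<j}\omega(k(t_j-t_i))|S_i| .
$$

*Proof.* By linearity take $S_j=\delta_{ji_0}$. Write $\rho_j=hy_j$ for $j>i_0$, and put $y_{i_0}=0$. Then
$$
y_j=-b_{i_0}H(t_j-t_{i_0})-h\sum_{i_0<i<j}b_iH(t_j-t_i)y_i .
$$
Fix $J$ and let $Y=\max_{i_0\le j\le J}|y_j|/\omega(k(t_j-t_{i_0}))$. We must show $Y\lesssim1$. Since $\omega(\xi)\omega(\xi')\le\omega(\xi+\xi')$, (7) gives $Y\le C+CY/|k|$. This settles all but finitely many $k$.

For each remaining $k$, define on $[\sigma_{i_0},\sigma_J]$
$$
y(\sigma)=-b_{i_0}H(\sigma-\sigma_{i_0})-h\sum_{\sigma_{i_0}<\sigma_i<\sigma}b_iH(\sigma-\sigma_i)y_i,\qquad \Omega(\sigma)=\omega(k(\sigma-\sigma_{i_0})).
$$
The function $y$ is Lipschitz because $H(0)=0$. The bounds on $H$ and $H'$ give
$$
|y|+|y'|\lesssim(1+Y)\Omega,\qquad |y(\sigma_j)-y_j|\lesssim h(1+Y)\Omega(\sigma_j).
$$
Any $m$ consecutive $b_i$ sum to $1$, and the corresponding intervals $I_i$ have total length $h$. Grouping terms in this way, the weighted sum in the definition of $y(\sigma)$ equals
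$$
\int_{\sigma_{i_0}}^\sigma H(\sigma-s)y(s)\,ds+O\big(h(1+Y)\Omega(\sigma)\big).
$$
Thus $y+H*y=O((1+hY)\Omega)$. The bound on $\Gamma_k$ yields $|y|\lesssim(1+hY)\Omega$. Hence $Y\le C(1+hY)$, and $Y\lesssim1$ for small $h$. ∎

## 5. Discrete echoes

### 5.1 Integer points near a curve

The next lemma is a variant of the second derivative test of Branton and Sargos [BS] that keeps track of spacing.

**Lemma 4.** Let $\varphi$ be $C^2$ on an interval of length $N$, with $0<\alpha\le\varphi''\le C_0\alpha$. Let $\mathcal S$ be a set of integers in this interval, at mutual distances at least $q_0>0$. Suppose $\operatorname{dist}(\varphi(x),\mathbb Z)\le\delta\le1$ on $\mathcal S$. Then
$$
\#\mathcal S\lesssim_{C_0}1+N(\alpha^{1/3}+\delta^{1/2})+q_0^{-1}(\delta/\alpha)^{1/2}.
$$

*Proof.* Attach to each $x\in\mathcal S$ a lattice point $(x,y)$ with $|y-\varphi(x)|\le\delta$. Going from left to right, partition these points greedily into maximal runs of consecutive collinear points.

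Consider a run $x_1<\dots<x_n$ with $n\ge2$, lying on the graph of an affine function $\ell$. Let $q$ be its smallest gap, and let $\psi=\varphi-\ell$. Then $\ell(\mathbb Z)\subset q^{-1}\mathbb Z$, and $|\psi|\le\delta$ on the run. If $n\ge3$, convexity at $x_1,x_{\lceil n/2\rceil},x_n$ gives
$$
\alpha n^2q^2\le36\delta. \tag{13}
$$
In particular, the last run has at most $2+6q_0^{-1}(\delta/\alpha)^{1/2}$ points.

Every other run has $n\ge2$ and is followed by a point off its line, with abscissa $x_1+L$. Here $L\ge(n-1)q$. Linear interpolation of $\psi$ at $x_1$ and $x_n$ gives
$$
\frac1q-\delta\le|\psi(x_1+L)|\le\delta+\frac{2\delta L}{(n-1)q}+\frac{C_0\alpha L^2}2 .
$$
Hence $1\le4\delta L/(n-1)+C_0\alpha qL^2/2$. So either $n\lesssim\delta L$ or $C_0\alpha qL^2\ge1$.

In the second case, if $n=2$ then $q\le L$ gives $n\lesssim\alpha^{1/3}L$. If $n\ge3$, then (13) gives $n^2\lesssim\delta L^2$. Thus in all cases $n\lesssim L(\alpha^{1/3}+\delta^{1/2})$. The lengths $L$ sum to at most $N$. ∎

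### 5.2 The echo kernel

A *vertex* is a pair $P=(j,k)$ with $j\ge0$ and $k\in\mathbb Z^d\setminus\{0\}$. Put $X_P=(k,kt_j)$. A *step* goes from $P'=(i,l)$ to $P=(j,k)$ with $i<j$. For a step, define
$$
\Delta=\langle X_P-X_{P'}\rangle,\qquad W=\log\frac{A(\sigma_i,X_P)}{A(\sigma_j,X_P)}\ge0,\qquad \kappa=\frac{W+\lambda\Delta^{1/3}}4 .
$$
We call $\kappa$ the *cost* of the step. Let $K$ be the operator on nonnegative functions of vertices with kernel
$$
K(P,P')=h(1+|t_j-t_i|)\,e^{-2\kappa}\,\mathbf 1_{i<j}.
$$

**Proposition 5.** There is $C_*$, independent of $h$, such that for all $n\ge0$ and all vertices,
$$(K^n1)(j,k)\le C_*^n\exp(\tau_j^{0.3}).$$

*Proof.* Put
$$
G(P)=h\tau_j/|k|,\qquad r(P)=\tau_j/|k|^2 .
$$
The second term of (10), with $y\asymp(|k|\tau_j)^{1/3}$, gives
$$
W\gtrsim|t_j-t_i|\,\tau_j^{-1/2}(1+r(P))^{-1/3}. \tag{14}
$$
We also use the identity
$$
k(t_j-t_i)=(l-k)t_i+(kt_j-lt_i), \tag{15}
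$$
whose last term has size at most $\Delta$.

Let $G_0$ be a large constant, to be fixed in Step 2. Call a step *resonant* if
$$
k\ne l,\qquad G(P)\ge G_0,\qquad \Delta\le G(P)^{0.01},\qquad r(P)\le G(P)^{0.01}.
$$
The *gain* of a step is $\log G(P)$ if it is resonant, and $0$ otherwise. Write $K=K_0\,e^{\text{gain}-\kappa}$.

**Step 1: $K_0$ has bounded row sums.** By (7) and $|k|\le|l|(1+|k-l|)$, for every $c>0$,
$$
h\sum_{P'}e^{-c\Delta^{1/3}}\lesssim h+|k|^{-1}. \tag{16}
$$
This handles the term $1$ in $1+|t_j-t_i|$. It also handles all steps with $k=l$ or $\Delta>\tau_j/10$, since for these $|t_j-t_i|\lesssim\Delta$.

For the other steps $\tau_j\ge10$, and (15) gives $2|k||t_j-t_i|\ge t_j-\Delta\ge\tau_j/2$. Together with the upper bound from (15), this yields
$$
\frac{\tau_j}{4|k|}\le|t_j-t_i|\lesssim\frac{\Delta\,\tau_j}{|k|}.
$$
By (14), $W\gtrsim r^{1/6}$ when $r\ge1$. By (16), the sum of $Ke^\kappa$ over these steps is therefore
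$$
\lesssim\frac{\tau_j}{|k|}\big(h+|k|^{-1}\big)e^{-cr^{1/6}}=(G+r)e^{-cr^{1/6}}.
$$
This is bounded if $G<G_0$ or $r>G^{0.01}$. The steps with $\Delta>G^{0.01}$ carry a further factor $\exp(-cG^{1/300})$. The remaining steps are resonant, and carry the factor $G^{-1}$ in $K_0$. Thus $\sum_{P'}K_0(P,P')\le C_*$, with $C_*$ depending on $G_0$.

**Step 2: a block of small cost has small gain.** A *chain* is a sequence of steps, each starting where the previous one ends.

*Claim.* Let a chain begin with a resonant step ending at $P_*=(j_*,k_*)$, and put $B=|k_*|^{0.3}$. If its remaining steps have total cost at most $B$, then the whole chain has total gain at most $B$.

Write $\mathsf k=|k_*|$, $\tau=\tau_{j_*}$, $G=G(P_*)$, $r=r(P_*)$ and $D=2G^{0.01}$. Since $G=rh\mathsf k$ and $h\le1$,
$$
\mathsf k\ge G^{0.99},\qquad \tau\ge G\mathsf k,\qquad r\le D .
$$
Below, $o(1)$ refers to $G_0\to\infty$ and is uniform in $h$ and in the chain. We consider only the steps after the first. They satisfy
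$$
\sum\Delta\le\Big(\sum\Delta^{1/3}\Big)^3\lesssim B^3=o(\mathsf k).
$$

Choose a signed coordinate vector $e$ with $x_*:=e\cdot k_*\ge\mathsf k/\sqrt d$. At each vertex $(j,k)$ from $P_*$ on, put $x=e\cdot k$ and $\eta=xt_j$. Let $\eta_*\asymp\mathsf k\tau$ be the value at $P_*$. Then
$$
|k-k_*|+|\eta-\eta_*|=o(\mathsf k). \tag{17}
$$
Consequently $x$, $|k|$, $t_j=\eta/x$, $G(P)$ and $r(P)$ all equal their values at $P_*$ up to factors $1+o(1)$.

Take a step with $l\ne k$, and let $a=e\cdot(l-k)$. By (15), $|t_j-t_i|\gtrsim\tau/\mathsf k\ge G$. Since $t_j-t_i\ge-1$, this difference is positive. The $e$-component of (15) now shows that
$$
a\ge1,\qquad t_j-t_i\asymp a\tau/\mathsf k .
$$
So $x$ decreases strictly at each such step, and is unchanged at the others. By (14), such a step has $W\gtrsim a\,r^{1/2}D^{-1/3}$. Hence $x$ ranges over an interval $[x_*-N,x_*]$ with
$$
N\lesssim B\,r^{-1/2}D^{1/3},\qquad N=o(\mathsf k). \tag{18}
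$$

We now count the resonant steps. They have distinct terminal values of $x$, and satisfy $1\le a\le\Delta\le D$. For such a step, $t_j=\eta/x$ and $t_i=\eta'/(x+a)$ with $|\eta-\eta'|\le D$. By (17),
$$
t_j-t_i=\eta_*\Big(\frac1x-\frac1{x+a}\Big)+O(D/\mathsf k).
$$
On the other hand, $t_j-t_i\in h(\mathbb Z+\gamma)$, where $\gamma$ is one of the at most $m^2$ differences of the numbers $c_0,\dots,c_{m-1}$.

Fix $a$ and $\gamma$. Let $\mathcal S$ be the corresponding set of terminal values, and put
$$
\varphi(x)=\frac{\eta_*}h\Big(\frac1x-\frac1{x+a}\Big)-\gamma .
$$
Since $1/(h\mathsf k)=r/G$, on $\mathcal S$ we have
$$\operatorname{dist}(\varphi(x),\mathbb Z)\le\delta:=CDr/G=o(1).$$
On $[x_*-N,x_*]$,
$$
|\varphi'|\asymp\frac{ar}h=\frac{ar^2\mathsf k}G,\qquad \varphi''\asymp\alpha:=\frac{ar^2}G .
$$
In particular $\delta/\min|\varphi'|\lesssim Dh/G=o(1)$. So the values of $\varphi$ at distinct points of $\mathcal S$ are near distinct integers, and differ by at least $\frac12$. Since $a\le G$, the points of $\mathcal S$ are separated by
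$$
q_0\gtrsim\max\big(1,(r^2\mathsf k)^{-1}\big)\ge(r^2\mathsf k)^{-1/4}.
$$
It follows that
$$
q_0^{-1}(\delta/\alpha)^{1/2}\lesssim D^{1/2}\mathsf k^{1/4},\qquad \alpha^{1/3}+\delta^{1/2}\lesssim D^{1/2}r^{1/2}G^{-1/3}.
$$
Lemma 4 and (18) give $\#\mathcal S\lesssim D(BG^{-1/3}+\mathsf k^{1/4})$.

Sum over $a\le D$ and $\gamma$, and include the first step. Each gain is at most $\log(2G)$, so the total gain is
$$
\lesssim G^{0.02}(\log G)\big(BG^{-1/3}+\mathsf k^{1/4}\big)=o(B).
$$
The last equality uses $G\le\mathsf k^{100/99}$ and $B=\mathsf k^{0.3}$. The claim follows by fixing $G_0$ large.

**Step 3: arbitrary chains.** Consider a chain ending at $(j,k)$. Start a block at its first resonant step, and extend it for as long as the hypothesis of the claim holds. Start the next block at the first resonant step after that block, and continue in this way.

Suppose a block does not end the chain. Take its steps other than the first, together with the step immediately following it. Their total cost exceeds the block's $B$, and hence its gain. These sets of steps are disjoint for different blocks.

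A block that ends the chain has gain at most $|k_*|^{0.3}\le\tau_j^{0.3}$. Therefore every chain satisfies
$$\sum(\text{gain}-\kappa)\le\tau_j^{0.3}.$$
Summing over chains of $n$ steps gives $K^n1\le e^{\tau_j^{0.3}}K_0^n1\le C_*^ne^{\tau_j^{0.3}}$. ∎

## 6. Stability uniformly in time

One estimate will control both the numerical solution and its error. Let $u,q,w$ be real, and suppose
$$
\partial_\sigma u=mb_j\big[Q_{t_j}(u,\mu+w)+Q_{t_j}(q,u)\big]\qquad(\sigma\in I_j). \tag{19}
$$
We assume that $u$ is right-continuous and piecewise $C^1$, with values in every Sobolev space with the chosen number of moments. Its only jumps are $e_n=u(nh)-u(nh-)$, with the convention $u(0-)=0$. Put $\Theta=\sum_{n\ge0}\|e_n\|_{2\lambda}$.

**Proposition 6.** There are $\varepsilon_1,h_0,C_1>0$ such that, for $h\le h_0$,
$$\sup_\sigma\|u(\sigma)\|_\lambda\le C_1\Theta$$
in each of the following cases:

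- **(A)** $q=u$, $w=0$ and $C_1\Theta\le\varepsilon_1$.
- **(B)** $\|q(\sigma)\|_{2\lambda}+\|w(\sigma)\|_{2\lambda}\le\varepsilon_1$ for all $\sigma$.

*Proof.* Let $N_j=\sup_{\sigma\le\sigma_j}\|u(\sigma)\|_{A(\sigma)}$, so that $N_0\le\Theta$. We prove $N_j\le C_1\Theta$ by induction. Assume this holds for $j\le J$. The implicit constants below do not depend on $C_1$ or $\varepsilon_1$.

**The density.** Expression (5) vanishes at $\xi=kt$. So, for $P=(j,k)$, the quantity $\rho_j(k)=\hat u(\sigma,X_P)$ is independent of $\sigma\in I_j$. Integrating (19) at the frequency $X_P$ gives the equation of Lemma 3, with
$$
\begin{aligned}
S_j(k)={}&\sum_{nh\le\sigma_j}\hat e_n(X_P)-\sum_{i<j}\sum_{l\neq0}mb_i(t_j-t_i)\frac{k\cdot l}{|l|^2}\\
&\times\int_{I_i}\Big[\rho_i(l)\,\hat w(\sigma,X_P-X_{P'})+\hat q(\sigma,X_{P'})\,\hat u(\sigma,X_P-X_{P'})\Big]d\sigma,
\end{aligned}
$$
where $P'=(i,l)$. Define
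$$
\mathfrak a(P)=|k|^{-1}e^{\tau_j^\theta}A(\sigma_j,X_P),\qquad z(P)=\mathfrak a(P)|\rho_j(k)| .
$$
By (9) and (11),
$$
\mathfrak a(P)\frac{|k|}{|l|}\lesssim\mathfrak a(P')\,e^{-W/2+\beta\Delta^{1/3}}. \tag{20}
$$
Here $\beta=3\lambda/2$ in general, and $\beta=\lambda/2$ if $\Delta\le\langle X_{P'}\rangle$. For $j\le J$, we split $\mathfrak a(P)|S_j(k)|$ into three parts.

1. *Jumps.* Since $\theta<1/3$, we have $\mathfrak a(P)\lesssim e^{2\lambda\langle X_P\rangle^{1/3}}$. By (8), the jumps contribute $O(\Theta)$.

2. *Echo terms.* In case (B), these are the terms containing $w$. They satisfy $|\hat w|\lesssim\varepsilon_1e^{-2\lambda\Delta^{1/3}}$. In case (A), they are the terms with $\Delta\le\langle X_{P'}\rangle$. There $\hat q(\sigma,X_{P'})=\rho_i(l)$ and $|\hat u(\sigma,X_P-X_{P'})|\lesssim\varepsilon_1e^{-\lambda\Delta^{1/3}}$. In both cases, (20) bounds the contribution by $C\varepsilon_1(Kz)(P)$.

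3. *The remaining terms $\hat q\hat u$.* For $\sigma\in I_i$, (11) gives
$$
\mathfrak a(P)|k||t_j-t_i|\lesssim e^{2\tau_j^\theta}A(\sigma_j,X_P)\lesssim e^{2\tau_i^\theta}A(\sigma,X_P).
$$
Apply (9) with $Y=X_{P'}$, taking $\beta=\lambda/2$ in case (A) and $\beta=3\lambda/2$ in case (B). With (8), this gives
$$
A(\sigma,X_P)\,|\hat q(\sigma,X_{P'})\,\hat u(\sigma,X_P-X_{P'})|\lesssim\varepsilon_1N_j\,e^{-\frac\lambda2\langle X_{P'}\rangle^{1/3}}.
$$
Since $h\sum_{i,l}\exp(2\tau_i^\theta-\frac\lambda2\langle l,lt_i\rangle^{1/3})\lesssim1$, these terms contribute $O(N_j)$.

By (20) with $k=l$, the kernel of Lemma 3, conjugated by $\mathfrak a$, is at most $CK$. Thus, on the vertices with time index at most $j$,
$$
z\le C(I+K)\big[(\Theta+N_j)1+\varepsilon_1Kz\big].
$$
Iterate this inequality. The iteration terminates because $K$ is strictly triangular in time. For small $\varepsilon_1$, Proposition 5 gives
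$$
z(j,k)\le(\Theta+N_j)\sum_{n\ge0}C^{n+1}\varepsilon_1^n\big[(I+K)^{n+1}K^n1\big](j,k)\lesssim(\Theta+N_j)\,e^{\tau_j^{0.3}}.
$$

We use this bound for $|k|\le\tau_j^3$, recalling that $\theta>0.3$. For $|k|>\tau_j^3$ we use (8) at time $\sigma_j$. Since $A$ decreases in time, we obtain
$$
\mathcal E(u)\lesssim\tau_j^{-3}(\Theta+N_j)\qquad(\sigma\in I_j,\ t=t_j,\ j\le J). \tag{21}
$$
We also have $\mathcal E(q)\lesssim\varepsilon_1\tau_j^{-3}$. This follows from (21) in case (A), taking $C_1\ge1$, and from (8) in case (B).

**The energy.** On $I_j$, Lemma 2 and (10) give
$$
\frac12\frac d{d\sigma}\|u\|_{A^L}^2\le(C\varepsilon_1-c)\,\tau_j^{-2}\|u\|^2_{\langle X\rangle_L^{1/6}A^L}+C\tau_j^{-2}(\Theta+N_j)\|u\|_{A^L}.
$$
The first term is nonpositive for small $\varepsilon_1$. Integrate, add the jumps, and let $L\to\infty$. For all $j\le J$, this yields
$$
N_{j+1}\le\Theta+Ch\sum_{i\le j}\tau_i^{-2}(\Theta+N_i).
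$$
Since $h\sum_i\tau_i^{-2}\lesssim1$, the discrete Gronwall lemma gives $N_{J+1}\le C'\Theta$, with $C'\geq 1$ independent of $C_1$. Choosing $C_1=C'$ closes the induction. ∎

## 7. Proof of the Theorem

**Parts (a) and (b).** Apply Proposition 6(A) to $u=g_h$, with $\lambda=\lambda_0/8$ and $M+p$ moments. The only jump is $e_0=f_0$, so
$$
\sup_\sigma\|g_h(\sigma)\|_{\lambda_0/8,M+p}\lesssim\varepsilon. \tag{22}
$$
Since $\widehat{\rho^n}(k)=\widehat{g^n}(k,knh)$ for $k\neq0$, (8) gives (a). Lemma 1 and (6) give
$$
\|\partial_\sigma g_h\|_{\lambda_0/16,M}\lesssim\varepsilon e^{-c\sigma^{1/3}}, \tag{23}
$$
which proves (b).

**The exact solution.** The bounds (22) and (23) did not use the order conditions beyond consistency. They therefore also hold, with $M+p$ moments, for Lie splitting ($m=1$, $b_0=1$).

Bounded sets for $\|\cdot\|_{\lambda_0/8,M+p}$ are precompact for $\|\cdot\|_{\lambda_0/16,M}$. By Arzelà–Ascoli, a subsequence of the Lie profiles converges locally uniformly in time as $h\to0$. By Lemma 1 with $n=0,1$, the limit solves $\partial_tg=Q_t(g,\mu+g)$. Smooth solutions of (1) with these moments are unique, by the usual weighted $L^2$ estimate. So the exact profile is global and satisfies (22). By Lemma 1 it also satisfies (23), and hence has a limit $g^\infty$.

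**The local error.** On $[nh,(n+1)h)$, let $\tilde g$ solve (6) with $\tilde g(nh)=g(nh)$. Proposition 6(A), applied with a single jump at $nh$, gives
$$\sup_\sigma\|\tilde g(\sigma)\|_{\lambda_0/16,M+p}\lesssim\varepsilon.$$
We claim that
$$
\|\tilde g((n+1)h-)-g((n+1)h)\|_{\lambda_0/32,M}\lesssim\varepsilon h^{p+1}e^{-c(nh)^{1/3}}. \tag{24}
$$

Put $t=nh$ and $V(t,u)=Q_t(u,\mu+u)$. Both $U(s)=g(t+hs)$ and $U(s)=\tilde g(t+hs)$ solve an equation of the form
$$
U'=h\,\mathsf b(s)\,V(t+h\,\mathsf c(s),U),\qquad U(0)=g(t),\qquad 0\le s<1 .
$$
For the exact flow, $(\mathsf b,\mathsf c)=(1,s)$. For the scheme, $(\mathsf b,\mathsf c)=(mb_\alpha,c_\alpha)$ on $[\alpha/m,(\alpha+1)/m)$. For $\nu\in\mathbb N_0^r$, let
$$
\mathcal I(\nu)=\int_{0<s_1<\dots<s_r<1}\prod_{i=1}^r\mathsf b(s_i)\,\mathsf c(s_i)^{\nu_i}\,ds .
$$
These numbers agree for the two choices of $(\mathsf b,\mathsf c)$ whenever $r+|\nu|\le p$. This is a classical form of the order conditions (compare [T]).

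To verify it, multiply (3) on the right by $e^{-h\mathsf X}$. The product of exponentials and $e^{h(\mathsf X+\mathsf Y)}$ then become the time-one values of the formal equation
$$
Z'=h\,\mathsf b(s)\,Z\,\big(e^{h\mathsf c(s)\operatorname{ad}_{\mathsf X}}\mathsf Y\big),\qquad Z(0)=1,
$$
for the two choices of $(\mathsf b,\mathsf c)$. These values are
$$
1+\sum_{r\ge1}\sum_\nu\frac{h^{r+|\nu|}}{\nu!}\,\mathcal I(\nu)\,(\operatorname{ad}_{\mathsf X}^{\nu_1}\mathsf Y)\cdots(\operatorname{ad}_{\mathsf X}^{\nu_r}\mathsf Y).
$$
The products are linearly independent, because their lexicographically leading words $\mathsf X^{\nu_1}\mathsf Y\cdots\mathsf X^{\nu_r}\mathsf Y$ are distinct. This proves the agreement.

Next define $V_1=V$ and
$$
V_r(\zeta_1,\dots,\zeta_r;u)=D_uV_{r-1}(\zeta_2,\dots,\zeta_r;u)\,[V(\zeta_1,u)].
$$
Each $V_r$ is a finite sum of nested expressions in $Q_{\zeta_1},\dots,Q_{\zeta_r}$. Their arguments are $u$ and $\mu$, and at least one argument is $u$. Suppose $\|u\|_{\lambda_0/16,M+p}\lesssim\varepsilon$ and $|\zeta_i-t|\lesssim1$. Repeated use of Lemma 1, with intermediate radii, gives
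$$
\|\partial_\zeta^\nu V_r(\zeta;u)\|_{\lambda_0/32,M}\lesssim\varepsilon e^{-ct^{1/3}}\qquad(r\le p+1,\ |\nu|\le p).
$$
Iterate the integral equation for $U$, using the chain rule, until the remainder contains $V_{p+1}$. Then Taylor expand each $V_r$ with $r\le p$ in its time variables, to degree $p-r$. In $\|\cdot\|_{\lambda_0/32,M}$, we obtain
$$
U(1-)=U(0)+\sum_{\substack{r\ge1\\ r+|\nu|\le p}}\frac{h^{r+|\nu|}}{\nu!}\,\mathcal I(\nu)\,\partial_\zeta^\nu V_r(t,\dots,t;U(0))+O\big(\varepsilon h^{p+1}e^{-ct^{1/3}}\big).
$$
The sum is the same for both flows, which proves (24).

**Part (c).** The difference $u=g_h-\tilde g$ solves (19) with $q=g_h$ and $w=\tilde g$. It starts from zero, and its jumps are the local errors (24). Take $\lambda=\lambda_0/64$ and $M$ moments. Then
$$
\Theta\lesssim\varepsilon h^{p+1}\sum_{n\ge0}e^{-c(nh)^{1/3}}\lesssim\varepsilon h^p .
$$
For small $\varepsilon_0$, Proposition 6(B) applies. Since $u(nh)=g^n-g(nh)$, it gives
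$$\sup_n\|g^n-g(nh)\|_{\lambda_0/64,M}\lesssim\varepsilon h^p.$$
Letting $n\to\infty$ gives the bound on $g_h^\infty-g^\infty$. ∎

## References

- [B] G. Bal, *Scattering theory and uniform-in-time convergence of splitting methods for the Schrödinger equation*, arXiv:2611.35474.
- [BMM] J. Bedrossian, N. Masmoudi, C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016).
- [BS] M. Branton, P. Sargos, *Points entiers au voisinage d'une courbe plane à très faible courbure*, Bull. Sci. Math. 118 (1994).
- [CCFM] F. Casas, N. Crouseilles, E. Faou, M. Mehrenberger, *High-order Hamiltonian splitting for Vlasov–Poisson equations*, arXiv:1510.01841.
- [CK] C. Z. Cheng, G. Knorr, *The integration of the Vlasov equation in configuration space*, J. Comput. Phys. 22 (1976).
- [CS] R. Carles, C. Su, *Scattering and uniform in time error estimates for splitting method in NLS*, Found. Comput. Math. 24 (2024).
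- [EO] L. Einkemmer, A. Ostermann, *Convergence analysis of Strang splitting for Vlasov-type equations*, arXiv:1207.2090.
- [FHR] E. Faou, R. Horsin, F. Rousset, *On numerical Landau damping for splitting methods applied to the Vlasov-HMF model*, arXiv:1510.06555.
- [GNR] E. Grenier, T. T. Nguyen, I. Rodnianski, *Landau damping for analytic and Gevrey data*, Math. Res. Lett. 28 (2021).
- [IPWW] A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, *Nonlinear Landau damping and wave operators in sharp Gevrey spaces*, arXiv:2405.04473.
- [L] Y. Luo, *Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold*, arXiv:2611.25540.
- [MV] C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011).
- [T] M. Thalhammer, *High-order exponential operator splitting methods for time-dependent Schrödinger equations*, SIAM J. Numer. Anal. 46 (2008).
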